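\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\def\epsilon{\varepsilon}
\def\d{\mathrm{d}}
\def\Cset{\mathbb{C}}
\def\Rset{\mathbb{R}}
\def\Dset{\mathbb{D}}
\def\Kset{\mathbb{K}}
\def\A{\mathscr{A}}
\def\M{\mathscr{M}}
\def\N{\mathscr{N}}
\def\R{\mathscr{R}}

\begin{document}

\title[Real-analytic nonintegrability near the primaries]
{Real-analytic nonintegrability of the restricted three-body problem near the primaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The question whether the circular restricted three-body problem is integrable goes back to Poincar\'e. For fixed masses, Yagasaki excluded complete sets of first integrals that are meromorphic on complex neighborhoods of the primaries. We prove nonintegrability near the primaries in the real phase space, for every mass ratio and on each sufficiently low energy level separately, in both the planar and the spatial case. We also show that the bounded component of each such level around either primary carries positive topological entropy. The proof finds split separatrices at a mean motion resonance of high order, whose width is itself exponentially small. It rests on a criterion that reduces the splitting to a property of the semistandard map.
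\end{abstract}
\maketitle

\section{Introduction}

We consider the circular restricted three-body problem in the rotating frame. It is the Hamiltonian system with
\begin{equation}\label{eqn:H}
H_n(x,p)=\tfrac12|p|^2+p_1x_2-p_2x_1
-\frac{1-\mu}{|x+\mu\mathbf e|}-\frac{\mu}{|x-(1-\mu)\mathbf e|},
\quad x,p\in\Rset^n,
\end{equation}
where $\mathbf e$ is the first unit vector, $\mu\in(0,1)$, and $n=2$ (planar case) or $n=3$ (spatial case). When $h$ is large and negative, the level $H_n=h$ has one component around each primary. We choose either primary and write $\M_n(h)$ for its component. Collisions are excluded, and the positions in $\M_n(h)$ lie within $O(1/|h|)$ of the primary.

Poincar\'e \cite{P92} proved that the planar problem has no additional first integral that is analytic also in $\mu$ near $\mu=0$. For fixed masses, real-analytic nonintegrability of the planar problem follows from transverse intersections of the invariant manifolds of infinity. These were found by Llibre and Sim\'o \cite{LS80} for small $\mu$, by Xia \cite{X92} outside an exceptional set of $\mu$, and by Guardia, Mart\'in and Seara \cite{GMS16} for all $\mu$. See \cite{GK26} for recent refinements and \cite{HW26} for the elliptic problem. The orbits in these works travel far from the primaries, so they do not restrict integrals defined only near a primary. Other results on homoclinic orbits and entropy \cite{A02,K26,LS25,LS26} concern energies from the first Lagrange value upward.

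Near the primaries, Yagasaki \cite{Y21} used differential Galois theory to show, for all $\mu$ and $n=2,3$, that there is no complete set of commuting integrals which are meromorphic on a \emph{complex} punctured neighborhood of a primary. A related theorem for Hill's problem is in \cite{MSS05}. Such arguments continue the integrals far into the complex domain. They do not apply to real-analytic integrals, which may extend only to an arbitrarily thin neighborhood of the real phase space.

Here we remove this restriction and also fix the energy. A function on a real-analytic manifold is called \emph{real-meromorphic} if it is locally a quotient of two complex-valued real-analytic functions. Two first integrals on an energy level are \emph{in involution} if their restrictions to local transversal sections Poisson commute.

\begin{thm}\label{thm:main}
For every $\mu\in(0,1)$ there is $h_0$ such that the following hold for either primary and every $h<h_0$.
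\begin{enumerate}
\item[(i)] $\M_2(h)$ contains a hyperbolic periodic orbit whose stable and unstable manifolds cross, with finite odd multiplicity, along a homoclinic orbit. The flow has positive topological entropy on a compact invariant subset of $\M_2(h)\subset\M_3(h)$.
\item[(ii)] Every real-meromorphic first integral on $\M_2(h)$ is constant.
\item[(iii)] Any two real-meromorphic first integrals in involution on $\M_3(h)$ are functionally dependent.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Let $\mu\in(0,1)$, $n\in\{2,3\}$, and let $U\subset\Rset^n$ be any punctured ball centered at a primary. Then \eqref{eqn:H} does not have $n$ functionally independent real-meromorphic first integrals in involution on $U\times\Rset^n$.
\end{cor}

Indeed, $n-1$ of these integrals would remain independent on $\M_n(h)$ for some very negative $h$. Restricting complex meromorphic integrals to the real phase space, one recovers Theorem~1.1 of \cite{Y21}.

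On $\M_2(h)$ the small body follows a Kepler ellipse that turns slowly in the rotating frame. We use a resonance at which it makes $q\asymp|h|^{3/2}$ revolutions during one turn of the ellipse. The resonant term is exponentially small in $q$, and the splitting of its separatrices is expected to be exponentially small once more. We do not estimate this splitting. Instead, we write the return map after $q$ revolutions as a recurrence
\begin{equation}\label{eqn:rec}
\partial_2\A(X_{j-1},X_j)+\partial_1\A(X_j,X_{j+1})=0.
\end{equation}
We continue the action $\A$ to complex ellipses whose empty focus nearly meets the other primary in the coordinate $x_1+ix_2$. There the resonant term is large and can be computed. On the way, \eqref{eqn:rec} passes through a regime where it converges to the semistandard map, and coinciding separatrices would give that map an invariant curve which it cannot have.

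The use of the semistandard map as a complex limit is due to Lazutkin \cite{L84}; see \cite{G99,BGM26} for the resulting theory. The splitting of its own separatrices is known \cite{S94}. Appendix~A proves the form we need by the idea of Ushiki \cite{U80}. Section~2 gives the criterion for \eqref{eqn:rec}. Section~3 proves parts (i) and (ii) of Theorem~\ref{thm:main}, and Section~4 proves part (iii).

\section{Splitting of separatrices for \eqref{eqn:rec}}

All objects in this section depend on a parameter $\epsilon\to0$, and $o(1)$ is uniform unless stated otherwise. Let $D\ge2$ be fixed, and let $Y,Y_1,\nu\to\infty$ with $\log\nu=o(Y)$. Put
\[
\Sigma=\{X\in\Cset:\ |\re X|<30,\ -Y_1<\im X<Y-D\}.
\]
Let $\A(X,X')$ be holomorphic for $X,X'\in\Sigma$ with $|X-X'|<1$, and set
\[
V(X)=\A(X,X)-\A(0,0),\qquad G=V'.
\]
Our hypotheses are as follows.
\begin{enumerate}
\item[\bf(A1)] $\partial_1\partial_2\A=-1+o(1)$.
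\item[\bf(A2)] There is a map $g(X)=X+2\pi+o(1)$ such that $G(g(X))=(1+o(1))G(X)$ whenever $X,g(X)\in\Sigma$. If in addition $G(X)=0$, then $V(g(X))=V(X)$.
\item[\bf(A3)] $G(iY+X)/\nu=i/(e^{iX}-1)+o(1)$ for bounded $X$ with $iY+X\in\Sigma$.
\item[\bf(A4)] $G(0)=0$ and $G(-\bar X)=-\overline{G(X)}$. On each compact subset of $|\re X|<30$ we have $G(\varphi(X))=(1+o(1))G_r(X)$, where $\varphi(X)=X+o(1)$ and $G_r(\bar X)=\overline{G_r(X)}$.
\end{enumerate}

\begin{thm}\label{thm:tool}
Assume {\rm(A1)--(A4)} and let $\epsilon$ be small. Then the constant solutions $0$ and $g(0)$ of \eqref{eqn:rec} are hyperbolic. The local unstable curve of the first and the local stable curve of the second continue as holomorphic graphs
\[
X_{j+1}=X_j+d^u(X_j),\qquad X_{j+1}=X_j+d^s(X_j)
\]
over fixed complex neighborhoods of $[0,4]$ and $[2,2\pi]$, respectively. Moreover, $d^u,d^s=O(e^{-Y/4})$, and $d^u\not\equiv d^s$ near $[2,4]$.
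\end{thm}

We first determine the shape of $G$ at every height. Write $\|G\|_y=\max_{-4\le s\le4}|G(s+iy)|$ and $k_0=\|G\|_0$. Limits are locally uniform in $|\re X|<30$.

\begin{lem}\label{lem:shape}
\
\begin{enumerate}
\item[(a)] $G/k_0\to\sin X$, and $k_0=o(e^{-Y/2})$.
\item[(b)] $G(iy+X)/G(iy)\to e^{-iX}$ if $y\to\infty$ and $Y-y\to\infty$.
\item[(c)] $\|G\|_{y+1}>2\|G\|_y$ for $1\le y\le Y-D-2$.
\end{enumerate}
\end{lem}

\begin{proof}
We pass to subsequences freely. Let $y_0=y_0(\epsilon)\in[-1,Y-D-1]$. We claim that $G(iy_0+X)/\|G\|_{y_0}$ has a limit $f$, which is given by (A3) if $Y-y_0$ is bounded, and is a nonzero linear combination of $e^{-iX},1,e^{iX}$ if $Y-y_0\to\infty$.

Let $y_1$ maximize $\|G\|_ye^{-3|y-y_0|/2}$ on $[-1,Y-D-1]$. On this interval,
\[
\|G\|_y\le\|G\|_{y_1}e^{3|y-y_1|/2}.
\]
If $Y-y_1$ is bounded, the claim for $y_1$ follows from (A3). Otherwise (A2) and the symmetry $X\mapsto-\bar X$ spread the bound across $|\re X|<30$, and the second part of (A4) extends it to bounded negative heights. By Montel's theorem $G(iy_1+X)/\|G\|_{y_1}$ has a nonzero limit $f$. It is $2\pi$-periodic and $O(e^{3|\im X|/2})$, so the claim holds for $y_1$.

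In both cases $\log\|f\|_y$ has Lipschitz constant less than $3/2$. In the first case the constant is at most $(1-e^{-D})^{-1}$, and in the second it is at most $1$ by the three-lines theorem. Maximality of $y_1$ therefore forces $y_1-y_0\to0$, which proves the claim.

For $y_0=0$ the limit is real on $\Rset$ and odd by (A4). Hence it is $\pm\sin X$.

Inequality (c) holds for bounded $y$ because $\cosh(y+1)>2\cosh y$ for $y\ge1$. It holds for bounded $Y-y$ by (A3). Suppose that it fails, and take the limit $f$ at the lowest height where it does. The ratio $\|f\|_{y+1}/\|f\|_y$ is then $2$ at $y=0$ and at least $2$ for $y<0$. Letting $y\to-\infty$ shows that $f$ is a multiple of $e^{-iX}$. But then the ratio is $e$, a contradiction. This proves (c), and the same reasoning now gives (b).

Finally, $G(iy)/i$ is real, does not vanish for $y\ge1$, and is positive near the top by (A3). So the sign in (a) is $+$. By (c), $k_0=O(2^{-Y}\nu)$.
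\end{proof}

\begin{lem}\label{lem:Z}
There are a real number $k=(1+o(1))k_0$ and a holomorphic coordinate $Z(X)$, with $Z(0)=0$, $Z(g(0))=2\pi$ and $Z'=1+o(1)$, such that $V=k(1-\cos Z)$. Its range contains the rectangle $|\re Z|<25$, $-9<\im Z<\log(1/k)+5$.
\end{lem}

\begin{proof}
Choose $y_*>1$ with $\|G\|_{y_*}=1$. Then $y_*\to\infty$ and $Y-y_*\to\infty$. We work in the rectangle $|\re X|<29$, $-10<\im X<y_*+10$.

By Lemma~\ref{lem:shape}, the zeros of $G$ there are simple and lie at $j\pi+o(1)$, $|j|\le9$. By (A2), $V$ vanishes at those with even $j$ and has a common value $2k$ at those with odd $j$. Since $V(-\bar X)=\overline{V(X)}$, the number $k$ is real.

The quotient $G^2/(V(2k-V))$ is holomorphic and equals $1+o(1)$. At bounded heights this follows from $V/k\to1-\cos X$, Hurwitz's theorem and the maximum principle. When $\im X\to\infty$, it follows from $V=(i+o(1))G$ and $k=o(G)$, which are consequences of (b) and (c).

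Let $Z$ be the primitive of the square root of this quotient with $Z(0)=0$. Then $(\d V/\d Z)^2=V(2k-V)$, so $V=k(1-\cos Z)$. The map $Z$ is univalent, preserves the imaginary axis, and sends $iy_*$ to $i\log(2/k)+o(1)$. This gives the range.
\end{proof}

Let $-\partial_1\partial_2\A=\mathscr T(Z,Z')=1+o(1)$ in the new coordinate. For three consecutive terms $Z-d^-,Z,Z+d$, equation \eqref{eqn:rec} reads
\[
\int_Z^{Z+d}\mathscr T(Z,s)\,\d s-\int_{Z-d^-}^Z\mathscr T(s,Z)\,\d s=k\sin Z.
\]
By Cauchy's inequality the derivatives of $\mathscr T$ are $o(1)$. Hence
\begin{equation}\label{eqn:std}
d-d^-=k\sin Z+o(1)\bigl(|d|^2+|d^-|^2+k|\sin Z|\bigr).
\end{equation}
When the terms are small, this can be solved holomorphically for $d$ or for $d^-$.

Let $T$ be a large constant, $\omega_c=(9+i)/10$, and
\[
\Dset=\{\omega:\ |\omega-\omega_c|<|i-\omega_c|-T\sqrt k\}.
\]
This disk contains $|\omega|\le1/3$, lies in $|\omega|<2.2$, and stays away from $-i$. Put
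\[
\Delta^u=4\arctan\Dset,\qquad
\Delta^s=\{2\pi-\bar Z:Z\in\Delta^u\},\qquad
u(Z)=2\sqrt k\sin(Z/2).
\]
Both domains lie well inside the rectangle of Lemma~\ref{lem:Z}. They contain $[0,4]$ and $[2,2\pi]$, respectively. Their intersection is connected, since in the variable $\omega=\tan(Z/4)$ it is the intersection of $\Dset$ with its reflection in the unit circle.

\begin{lem}\label{lem:graph}
If $T$ is large and $\epsilon$ is small, there are holomorphic functions $v^u$ on $\Delta^u$ and $v^s$ on $\Delta^s$, with $|v^{u,s}-1|\le1/20$, which have the following properties. The graph $d=uv^u$ is backward invariant and its backward orbits tend to $Z=0$. The graph $d=uv^s$ is forward invariant and its forward orbits tend to $Z=2\pi$.
\end{lem}

\begin{proof}
Constants in this proof do not depend on $T$. On $\Dset$ we have $u=4\sqrt k\,\omega/(1+\omega^2)$ and
\[
w:=\sqrt k+|u|\asymp\sqrt k/|\omega-i|\le1/T.
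\]
Let $v$ be any holomorphic function with $|v-1|\le1/20$. Set $d=uv$, solve for $d^-$, and put $Z^-=Z-d^-$. Since $k\sin Z=uu'=O(|u|w)$, equation \eqref{eqn:std} gives
\[
\omega^-=\omega-\sqrt k\,\omega(v+O(w))=(1-\sqrt k)\omega+\sqrt k\,\chi,
\qquad|\chi|\le|\omega|/15<1/6.
\]
Thus $|\omega^-|\le(1-\sqrt k/2)|\omega|$. By convexity $\omega^-\in\Dset$ and
\[
\dist(\omega^-,\partial\Dset)\ge(1-\sqrt k)\dist(\omega,\partial\Dset)+\sqrt k/6.
\]
Each step has length $O(\sqrt k)$. The iterates $Z_j$ of $Z\mapsto Z^-$ therefore satisfy $|\omega_j-i|\gtrsim\min(1,|\omega_0-i|+j\sqrt k)$, and
\begin{equation}\label{eqn:sum}
\sum_{j\ge0}|u(Z_j)|^2w(Z_j)\lesssim|u(Z_0)|^2.
\end{equation}

Consider the change of the pendulum energy in one step,
\[
E_v(Z)=\bigl(d^2-u(Z)^2\bigr)-\bigl((d^-)^2-u(Z^-)^2\bigr).
\]
We have $(u^2)'=2k\sin Z$ and $(u^2)''=O(w^2)$, so \eqref{eqn:std} yields $|E_v|\lesssim|u|^2w(w+o(1))$. Define $\tilde v$ near $1$ by
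\[
u(Z_0)^2(\tilde v(Z_0)^2-1)=\sum_{j\ge0}E_v(Z_j).
\]
By \eqref{eqn:sum}, $\tilde v$ is holomorphic and $|\tilde v-1|\lesssim1/T+o(1)$. The series converges uniformly in $v$. So $v\mapsto\tilde v$ is a continuous self-map of a compact convex set in the topology of locally uniform convergence, and the Schauder--Tychonoff theorem gives a fixed point $v^u$. Subtracting its defining identities at $Z$ and $Z^-$ gives $d^-=(uv^u)(Z^-)$, which is the invariance.

For $v^s$, apply the same argument to forward steps, using the variable $\tan((2\pi-Z)/4)$ in the conjugate disk.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tool}]
By \eqref{eqn:std}, the multipliers at $Z=0$ and $Z=2\pi$ are $\exp(\pm(1+o(1))\sqrt k)$. Lemma~\ref{lem:graph} provides the graphs and their bounds.

Suppose that the graphs coincide along a sequence $\epsilon\to0$. Then $v^u=v^s$ on all of $\Delta^u\cap\Delta^s$. Near $\omega=i$ use the coordinate $t=-2i/u$, so that $\omega-i=i\sqrt k\,t+O(k)$ for bounded $t$. The domains $\Delta^u$ and $\Delta^s$ converge to the half-planes
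\begin{equation}\label{eqn:Pi}
\Pi^u=\{-\re t-\im t>\sqrt2\,T\},\qquad
\Pi^s=\{\re t-\im t>\sqrt2\,T\}.
\end{equation}
In the variables $\xi=\frac12ke^{-iZ}$, $\eta=-id$, the recurrence \eqref{eqn:std} converges to the semistandard map
\begin{equation}\label{eqn:ssm}
\mathscr F(\xi,\eta)=(\xi e^\eta,\ \eta+\xi e^\eta).
\end{equation}
By Montel's theorem, the two graphs converge along a subsequence to curves $(2/t^2,-2v^{u,s}(t)/t)$, $t\in\Pi^{u,s}$. These are backward and forward invariant, respectively, and they agree over $\Pi^u\cap\Pi^s$. This contradicts Lemma~\ref{lem:ssm}.
\end{proof}

\section{Planar case}

We prove parts (i) and (ii) of Theorem~\ref{thm:main} for the primary of mass $m=1-\mu$. The other primary is handled by rotating the plane through $\pi$ and exchanging $\mu$ with $1-\mu$. Constants may depend on $\mu$.

Put $z=x_1+\mu+ix_2$ and $p=p_1+i(p_2+\mu)$, and define $a$ by $h+\mu+\mu^2/2=-m/(2a)$. Then
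\begin{gather*}
H_2-h=\tfrac12|p|^2-\im(\bar zp)-\frac m{|z|}+\frac m{2a}-\mu W(z,\bar z),\\
W(z,z^*)=(1-z)^{-1/2}(1-z^*)^{-1/2}-1-\tfrac12(z+z^*).
\end{gather*}
We use Levi-Civita variables in the form
\begin{gather*}
z=a(A+B)^2,\qquad p=i\sqrt{m/a}\,\frac{A-B}{\bar A+\bar B},\\
N=|A|^2+|B|^2,\quad L=|A|^2-|B|^2,\quad
\varpi=\arg(AB),\quad\psi=\tfrac12\arg(A/B),
\end{gather*}
with $\varpi$ taken modulo $2\pi$ and $\psi$ modulo $\pi$. Up to an exact form, $\re(\bar p\,\d z)$ equals $\sqrt{ma}\,(L\,\d\varpi+2N\,\d\psi)$. With $\epsilon=a^{3/2}m^{-1/2}$, the equation $H_2=h$ becomes
\begin{equation}\label{eqn:K}
N=1+\rho\Bigl(\epsilon L+\frac{\mu a}mW\Bigr),\qquad
\rho=\frac{|z|}a=N+\sqrt{N^2-L^2}\cos2\psi.
\end{equation}
Let $P_r$ be the map from $\psi=0$ to $\psi=\pi$ along the flow, in the coordinates $(\varpi,L)$. No collisions occur when $L$ is bounded away from zero.

We now complexify, write $z^*$ for the continuation of $\bar z$, and set
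\[
\theta=\varpi-i\log\bigl(2a\sqrt{N^2-L^2}\bigr),\qquad
\tau=\psi-\frac i4\log\frac{N+L}{N-L},\qquad\zeta=e^{i\theta}.
\]
Thus $e^{2i\tau}=A/B$, and $\zeta=4aAB$ is, to leading order, the empty focus of the ellipse. The form $L\,\d\theta+2N\,\d\tau$ differs from $L\,\d\varpi+2N\,\d\psi$ by $-i\,\d L$. With
\[
\sigma=\epsilon^{1/3},\qquad\ell=\sigma L,\qquad\beta=\mu m^{-2/3},\qquad
\Gamma=\sigma N\cos\tau-i\ell\sin\tau,
\]
we have $\sigma\rho=2\Gamma\cos\tau$, and \eqref{eqn:K} takes the form
\begin{equation}\label{eqn:N}
N=1+2\sigma\Gamma\cos\tau\,\bigl(\ell+\beta W(z,z^*)\bigr),\quad
z=\zeta\cos^2\tau,\quad z^*=\frac{4m^{2/3}\sigma^2\Gamma^2}\zeta.
\end{equation}
Let $\N(\tau,\theta,\ell)$ be the solution near $1$. It is $\pi$-periodic in $\tau$, and the equations of motion are
\begin{equation}\label{eqn:ode}
\dot\theta=-2\sigma\,\partial_\ell\N,\qquad
\dot\ell=2\sigma\,\partial_\theta\N,
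\end{equation}
where the dot denotes $\d/\d\tau$. Let $P$ be the map from $\tau=0$ to $\tau=\pi$ along real $\tau$. The system has the two symmetries
\begin{equation}\label{eqn:sym}
(\tau,\sigma)\mapsto(-\tau,-\sigma),\qquad
(\tau,\theta,\ell)\mapsto(-\bar\tau,-\bar\theta,\bar\ell),
\end{equation}
the second for real $\sigma$.

Let $\gamma=6\pi(1-\mu/4)$. Since $2\pi/\gamma<1/2$, for \emph{every} small $\epsilon$ there is an integer $q$ such that
\[
L_*:=\frac{2\pi}\gamma\Bigl(\frac1\epsilon-q\Bigr)\in[0.2,0.7].
\]
Put $\theta_\flat=-i\log(2a\sqrt{1-L_*^2})$. Real orbits with $L\approx L_*$ have $\im\theta\approx\im\theta_\flat$, that is, $|\zeta|\asymp\sigma^2$. We have to control $P$ from there up to a distance $O(\epsilon)$ from the singularity $\zeta=1$. We use the weights
\[
\delta=|1-\zeta|,\qquad\kappa=\sigma^2\delta^{-13/20},\qquad\varrho=\sigma+|\zeta|.
\]
Note that $\kappa\le\sigma^{1/20}$ when $\delta\ge\epsilon$. Let $W_0(z)=W(z,0)$ and
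\begin{equation}\label{eqn:M}
M(\theta)=\frac{4\beta}\pi\int_0^{\pi/2}W_0(\zeta\cos^2\tau)\cos^2\tau\,\d\tau
=2\beta\sum_{j\ge2}b_jb_{j+1}\zeta^j,
\end{equation}
where $b_j=4^{-j}\binom{2j}j\sim(\pi j)^{-1/2}$ and the series is valid for $|\zeta|<1$. For a large constant $D_0$, let $\R$ be the region
\begin{gather*}
|\arg(1-\zeta)|\le2\pi/3,\qquad|\zeta|\le3/2,\qquad\im\theta\le\im\theta_\flat+5,\\
\delta\ge D_0\epsilon,\qquad|\ell+M(\theta)|\le4\varrho.
\end{gather*}
There $M=O(\log(2+1/\delta))$ and $M^{(j)}=O(\delta^{-j})$ for $j\ge1$.

\begin{lem}\label{lem:P}
The maps $P^{\pm1}$ are holomorphic on $\R$, and $(\theta',\ell')=P(\theta,\ell)$ satisfies
\begin{gather*}
\theta'=\theta-2\pi\epsilon+e_1,\qquad
\ell'=\ell+\pi\epsilon\bigl(M'(\theta)+M'(\theta')\bigr)+e_2,\\
|e_1|+|\partial_\ell e_1|+\delta|e_2|\lesssim\epsilon\kappa,\qquad
\partial_\ell\ell'=1+o(1).
\end{gather*}
For $|I|\le\sigma$, the mean $J(I)$ of $e_1(\theta,I-M(\theta))$ over a horizontal period with $\im\theta>0$ is independent of $\im\theta$, and
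\begin{equation}\label{eqn:J}
J(I)=-\gamma\sigma^5I+O(\sigma^7).
\end{equation}
\end{lem}

\begin{proof}
All estimates below hold on a somewhat larger region of the same form, so Cauchy's inequalities are available.

\emph{Step 1: half a revolution.} Let $|\zeta|\ge1/4$. Put $\lambda=C_1\delta^{-1/16}$, with $C_1$ so large that $\lambda\ge1$ and $|\ell|\le\lambda/2$. In this step we allow any initial value $|\ell|\le\lambda$, and we regard $\sigma$ as a complex parameter with $|\sigma|\le c_1\delta^{5/16}$. For small $c_1$, the quantities
\[
|\sigma|\lambda^5,\qquad|\sigma|^2\lambda^2\delta^{-1/2},\qquad|\sigma|^3/(\lambda\delta)
\]
are small. Let $0\le\tau\le\pi/2$ and $r=\delta+\tau^2$, with $\delta$ evaluated at the initial point. Since $1-z=\sin^2\tau+(1-\zeta)\cos^2\tau$, we have $|1-z|\gtrsim r$ as long as $\theta$ moves by less than a small multiple of $r$. If also $|\ell|\le4\lambda$, then
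\[
|W|\lesssim r^{-1/2},\qquad|W-W_0|\lesssim|\sigma|^2\lambda^2r^{-1/2},\qquad
|\partial_\theta W|\lesssim r^{-3/2}.
\]
So \eqref{eqn:N} is a contraction for $N$ near $1$. With $Q=\ell+\beta W_0(z)$ it gives
\[
\N=1-i\sigma\ell Q\sin2\tau+2\sigma^2Q\cos^2\tau
+O\bigl(|\sigma|^3\lambda^3r^{-1/2}+|\sigma|^4\lambda^2r^{-1}\bigr).
\]
By Cauchy's inequality in $\ell$ and implicit differentiation in $\theta$,
\begin{align*}
\dot\theta&=2i\sigma^2(2\ell+\beta W_0)\sin2\tau-4\sigma^3\cos^2\tau
+O\bigl(|\sigma|^4\lambda^2r^{-1/2}+|\sigma|^5\lambda r^{-1}\bigr),\\
|\dot\ell|&\lesssim(|\sigma|^3+|\sigma|^2\lambda\tau)r^{-3/2}.
\end{align*}
Hence $|\theta(\tau)-\theta(0)|\lesssim|\sigma|^2\lambda^2\tau\ll r$ and $|\ell(\tau)-\ell(0)|\ll\lambda$. The solution therefore exists up to $\tau=\pi/2$.

We integrate the term $4i\sigma^2\ell\sin2\tau$ by parts, using $\int\tau^2|\dot\ell|\,\d\tau\lesssim|\sigma|^2\lambda$. In the term containing $W_0$ we freeze $\theta$, which costs $O(|\sigma|^4\lambda^3)$. This gives
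\begin{equation}\label{eqn:half}
(\theta-4i\sigma^2\ell)\big|_{\tau=\pi/2}=\theta(0)+2i\beta\sigma^2\Omega(\zeta)+O(|\sigma|^3),
\end{equation}
where $\Omega(\zeta)=\int_0^1W_0(\zeta s)\,\d s$ and $|\Omega'|\lesssim\delta^{-1/2}$.

\emph{Step 2: parity.} Let $\Phi_\pm$ send the initial point to the value of $(\theta-4i\sigma^2\ell,\ell)$ at $\tau=\pm\pi/2$. By \eqref{eqn:sym}, $\Phi_-$ is obtained from $\Phi_+$ by changing the sign of $\sigma$. The vector field is $O(\sigma^2)$, so the coefficients of $\sigma^2$ and $\sigma^3$ are found by integrating it at the frozen initial point. Separating even and odd parts, we obtain
\[
\Phi_\pm=\mathrm{id}+(E_1,E_2)\pm\bigl(-\pi\sigma^3+O_1,\ \pi\sigma^3M'+O_2\bigr).
\]
We return to the true value of $\sigma$, which is $o(\delta^{5/16})$. Cauchy's inequality in $\sigma$, applied to \eqref{eqn:half} and to $|\ell(\pi/2)|\le2\lambda$, gives
\begin{align*}
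E_1&=2i\beta\sigma^2\Omega+O(\sigma^4\delta^{-5/16}),&O_1&=O(\sigma^5\delta^{-5/8}),\\
E_2&=O(\sigma^2\delta^{-9/16}+\sigma^4\delta^{-21/16}),&O_2&=O(\sigma^5\delta^{-13/8}).
\end{align*}
Use the norm $|\theta|+\delta|\ell|$, and recall that $\sigma^2\le\delta^{2/3}$. Then $(E_1,E_2)$ has Lipschitz constant $O(\kappa)$, while $(O_1,O_2)$ has size $O(\epsilon\kappa)$ and Lipschitz constant $O(\epsilon\kappa/\delta)$. The remaining term has size $O(\epsilon)$ and Lipschitz constant $O(1/D_0)$.

The map $P$ is defined by $\Phi_-(\theta',\ell')=\Phi_+(\theta,\ell)$. By contraction, this equation can be solved for either point within a distance $O(\epsilon)$ of the other. It gives $|e_1|+\delta|e_2|\lesssim\epsilon\kappa$. The bounds on the $\ell$-derivatives follow from Cauchy's inequality.

\emph{Step 3: small $\zeta$.} Replace $W$ by its truncation
\[
W^0=W_0(z)+\tfrac12z^*\bigl((1-z)^{-1/2}-1\bigr).
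\]
Since $zz^*$ does not contain $\zeta$, the truncated system is holomorphic at $\zeta=0$. Steps 1 and 2 apply to it without a lower bound on $|\zeta|$. They give remainders $e_1^0,e_2^0$ with the asserted bounds.

On $\R$ with $|\zeta|\le1/2$ we have $|\Gamma|\lesssim\varrho$ along the solution, and $W-W^0=O(|z^*|^2)$. So the truncation changes $\N$ by $O(\sigma^5\varrho^5|\zeta|^{-2})$. By Cauchy's inequality with radius $\varrho$ in $\ell$ and by Gronwall's inequality, it changes $P$ by $O(\sigma^6\varrho^4|\zeta|^{-2})$ and $\partial_\ell P$ by $O(\sigma^6\varrho^3|\zeta|^{-2})$. Both are $O(\sigma^5)$ because $|\zeta|\gtrsim\sigma^2$. This proves the bounds on all of $\R$.

The mean $J(I)$ is independent of the height by Cauchy's theorem. Computing it on $|\zeta|=\sigma$ gives $J(I)=e_1^0|_{\zeta=0,\ell=I}+O(\sigma^8)$. At $\zeta=0$ the truncated equation is
\[
N=1+2\sigma\Gamma\cos\tau\,(\ell+\mu\sigma^2\Gamma^2\cos^2\tau),
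\]
and $\ell$ is conserved. The $\tau$-mean of its solution is even in $\sigma$. The coefficient of $\sigma^4$ in the solution is $\ell^2(4\cos^4\tau-6\mu\sin^2\tau\cos^4\tau)$, so the mean is
\[
1+\sigma^2\ell+\tfrac32(1-\mu/4)\sigma^4\ell^2+O(\sigma^6).
\]
Now \eqref{eqn:J} follows from \eqref{eqn:ode}.
\end{proof}

We next construct orbits that make one full turn. They may start and end near the singularity, so we parametrize them from the middle. Fix a constant $D$ much larger than $D_0$. Let
\[
|\re\theta^0|\le40\epsilon,\qquad
\tfrac12D\epsilon\le\im\theta^0\le\im\theta_\flat+4,\qquad|\hat L-L_*|\le1/5.
\]
Put $I=\sigma\hat L$, $J=J(I)$, $j_0=\lfloor q/2\rfloor$ and $s_j=\theta^0+j(J-2\pi\epsilon)$. By \eqref{eqn:J},
\begin{equation}\label{eqn:sq}
s_q=\theta^0-2\pi-\gamma\epsilon(\hat L-L_*)+o(\epsilon).
\end{equation}
Let $\delta_j,\kappa_j$ be the weights at $s_j$. Then $\delta_j\asymp\min(1,\im\theta^0)+\epsilon\min(j,q-j)$.

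\begin{lem}\label{lem:orbit}
There is an orbit $(\theta_j,\ell_j)_{0\le j\le q}$ of $P$ in $\R$, holomorphic in $(\theta^0,\hat L)$, such that, with $I_j=\ell_j+M(\theta_j)$,
\[
\theta_j=s_j+O(\kappa_j\delta_j)+o(\epsilon),\qquad
|I_j-I|\lesssim\kappa_j+\epsilon^2/\delta_j^2.
\]
Moreover, $\theta_0=s_0+o(\epsilon)$, $\theta_q=s_q+o(\epsilon)$, $I_{j_0}=I$ and $\partial\theta_{j_0}/\partial\theta^0=1+o(1)$.
\end{lem}

\begin{proof}
Let $e(\theta)=e_1(\theta,I-M(\theta))$. On the neighborhood of width $c\delta$ of the line $\theta^0+\Rset$, where $c$ is a small constant, define
\[
\Theta(\theta)=\theta+\frac1{2\pi\epsilon}\int_{\theta^0}^\theta(e(s)-J)\,\d s.
\]
Then $\Theta'=1+O(\kappa)$ and $\Theta''=O(\kappa/\delta)$. The function $\Theta(\theta)-\theta$ is $2\pi$-periodic, and integrating from the nearest point of $\theta^0+2\pi\mathbb Z$ shows that it is $O(\kappa\delta)$.

Define the orbit by $\Theta(\theta_{j_0})=s_{j_0}$ and $I_{j_0}=I$. Then $\partial\theta_{j_0}/\partial\theta^0=\Theta'(\theta^0)/\Theta'(\theta_{j_0})$. As long as the orbit stays in $\R$ and $|\theta_j-s_j|\ll\delta_j$, Lemma~\ref{lem:P} and the trapezoidal rule give
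\begin{align*}
|I_{j+1}-I_j|&\lesssim\epsilon\kappa_j/\delta_j+\epsilon^3/\delta_j^3,\\
|\Theta(\theta_{j+1})-\Theta(\theta_j)-(J-2\pi\epsilon)|
&\lesssim\epsilon\kappa_j\bigl(|I_j-I|+\kappa_j+\epsilon/\delta_j\bigr).
\end{align*}
Summing the first inequality outward from $j_0$ gives the bound on $I_j-I$. Summing the second then gives $|\Theta(\theta_j)-s_j|\lesssim\epsilon\sigma^{1/20}$, because
\[
\sum_j\kappa_j^2\lesssim\sigma^{1/10},\qquad
\sum_j\epsilon\kappa_j/\delta_j\lesssim\sigma^{1/20}.
\]
It follows that $\theta_j-s_j=o(\delta_j)$. Also $I_j-I$ is $O(\sigma^2)$ where $|\zeta|\le1/2$, and $O(D^{-2})+o(1)$ elsewhere. So the standing conditions persist, by induction in both directions. The estimates at the endpoints hold because $\Theta$ fixes $\theta^0$ and $\theta^0-2\pi$.
\end{proof}

Before verifying (A1)--(A4), we relate $P$ to the real dynamics. Let $R$ and $R_r$ be $P^q$ and $P_r^q$ followed by the translation of the angle by $2\pi$.

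If $|\im(\theta-\theta_\flat)|\le4$, then $\delta\asymp1$, and the preceding proof works for any $\re\theta^0$ with $j_0=0$. In this zone $z,z^*=O(\sigma^2)$ for bounded $L$ and bounded complex $\tau$. Hence $\N=1+O(\epsilon)$ and $\partial_\theta\N=O(\epsilon^2)$. Since $\theta_j=\theta-2\pi j/q+o(1)$, the total change of $L$ is, up to $o(\epsilon)$, a Riemann sum of the $\theta$-derivative of a periodic function of size $O(\epsilon^2)$. Therefore
\begin{equation}\label{eqn:R}
R(\theta,L)=\bigl(\theta-\gamma\epsilon(L-L_*)+o(\epsilon),\ L+o(\epsilon)\bigr),
\qquad|L-L_*|<1/6.
\end{equation}
Following solutions from $\psi=0$ to $\tau=0$ along a straight segment in $\tau$ gives a holomorphic map
\[
\Psi(\varpi,L)=\bigl(\varpi-i\log(2a\sqrt{1-L^2})+O(\epsilon),\ L+O(\epsilon^2)\bigr),
\qquad|\im\varpi|<2,
\]
with $\Psi\circ P_r=P\circ\Psi$. So $R_r$ also has the form \eqref{eqn:R}, on a slightly smaller domain. There are thus unique real-analytic functions $\Lambda=L_*+o(1)$ and $G_r$ such that
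\[
R_r(\varpi,\Lambda(\varpi))=\bigl(\varpi,\ \Lambda(\varpi)+G_r(-\varpi/\epsilon)/\gamma\bigr),
\qquad|\im\varpi|<1.
\]
The reversibility $(\psi,\varpi)\mapsto(-\psi,-\varpi)$ shows that $G_r$ is odd. Hence $\mathbf p_0=(0,\Lambda(0))$ is a fixed point of $R_r$.

Let $\theta_*$ be the $\theta$-coordinate of $\Psi(\mathbf p_0)$. It equals $\theta_\flat+o(1)$, and it is purely imaginary by \eqref{eqn:sym}. We set
\[
X=(\theta_*-\theta)/\epsilon,\qquad Y=\im\theta_*/\epsilon,\qquad
Y_1=1/\epsilon,\qquad\nu=4\beta\gamma/\sigma.
\]
Let $X^0,X,X'$ correspond to $\theta^0,\theta_0,\theta_q+2\pi$. By Lemma~\ref{lem:orbit} and \eqref{eqn:sq},
\begin{equation}\label{eqn:XX}
X=X^0+o(1),\qquad X'=X^0+\gamma(\hat L-L_*)+o(1).
\end{equation}
This holomorphic map is uniformly close to an invertible affine map on a convex domain. So $(X,X')$ can serve as parameters of the orbits for $|\re X|<39$, $|X-X'|<2$ and all heights within $1$ of those of $\Sigma$. Integrating along the corresponding solution of \eqref{eqn:ode}, we define
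\[
\A(X,X')=-\frac\gamma\epsilon\int_0^{q\pi}(L\dot\theta+2\N)\,\d\tau.
\]
With $L_j=\ell_j/\sigma$ we have $\d\A=\gamma(L_q\,\d X'-L_0\,\d X)$. Hence \eqref{eqn:rec} describes the orbits of $R$, and
\[
G(X)=\gamma(L_q-L_0)\big|_{X'=X}.
\]

\begin{lem}\label{lem:A}
The function $\A$ satisfies {\rm(A1)--(A4)}.
\end{lem}

\begin{proof}
(A1). The form $\d L\wedge\d\theta$ is invariant under $P$. At $j=0$ it equals $\epsilon(\partial L_0/\partial X')\,\d X\wedge\d X'$. At $j=j_0$, by Lemma~\ref{lem:orbit} and \eqref{eqn:XX}, it equals
\[
\d\hat L\wedge\d\theta_{j_0}=(1+o(1))(\epsilon/\gamma)\,\d X\wedge\d X'.
\]
Thus $\partial_1\partial_2\A=-\gamma\,\partial L_0/\partial X'=-1+o(1)$.

(A2). Let $K(X,X')=\ell_q-\ell_0$. This function is bounded by Lemma~\ref{lem:orbit}, and so are its derivatives. For $X'=X$, the two endpoints of the orbit differ by $(0,K(X,X))$ modulo $2\pi$ in the angle. Apply $P$ to both. By Lemma~\ref{lem:P}, the images have $X$-coordinates
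\[
g(X)=X+2\pi+o(1),\qquad\tilde g(X)=g(X)+O(\kappa)K(X,X),
\]
and their $\ell$-coordinates differ by $(1+o(1))K(X,X)$.

These images are the endpoints of the orbit with parameters $(g(X),\tilde g(X))$. For bounded $X$ this holds because the angle in \eqref{eqn:R} is injective in $L$, and it persists by analytic continuation. Consequently
\[
K(g,g)=K(g,\tilde g)+O(|g-\tilde g|)=(1+o(1))K(X,X).
\]
If $G(X)=0$, the orbit is closed, and shifting its starting point does not change its action.

(A3). Let $X'=X$ and $\im\theta_0=O(\epsilon)$. By Lemma~\ref{lem:orbit},
\[
\theta_j=\theta_0-2\pi j/q+O(\kappa_j\delta_j)+o(\epsilon).
\]
We sum the second equation of Lemma~\ref{lem:P}. The remainders $e_2$ and the displacements of the $\theta_j$ contribute at most a constant times $\sum_j(\epsilon\kappa_j/\delta_j+o(\epsilon^2)/\delta_j^2)$, which is $o(1)$. By \eqref{eqn:M},
\begin{align*}
\ell_q-\ell_0&=2\pi\epsilon\sum_{j=0}^{q-1}M'(\theta_0-2\pi j/q)+o(1)\\
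&=4\pi i\beta\,\epsilon q\sum_{l\ge1}lq\,b_{lq}b_{lq+1}e^{ilq\theta_0}+o(1)
=\frac{4i\beta}{e^{-iq\theta_0}-1}+o(1).
\end{align*}
Since $-q\theta_0=X-iY+o(1)$, this is (A3).

(A4). We have $G(0)=0$ by the choice of $\theta_*$. The second symmetry in \eqref{eqn:sym} conjugates $R$ to $R^{-1}$. It gives $G(-\bar X)=-\overline{G(X)}$ for bounded $X$, hence everywhere.

Let $\mathbf p=\Psi(\varpi,\Lambda(\varpi))$ with $\varpi=-\epsilon X$, and let $\varphi(X)$ be its $X$-coordinate. Since $\Lambda'=o(1)$, we have $\varphi(X)=X+o(1)$ for bounded $X$. In the coordinates $(\theta,L)$,
\[
R(\mathbf p)-\mathbf p=\bigl(O(1),\ 1+o(1)\bigr)G_r(X)/\gamma.
\]
By \eqref{eqn:R}, changing $L$ by $O(|G_r(X)|/\epsilon)$ makes the angular displacement vanish. This changes the displacement of $L$ by $o(|G_r(X)|)$. So $G(\varphi(X))=(1+o(1))G_r(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(i)} and {\rm(ii)}]
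By Theorem~\ref{thm:tool}, the points $\mathbf p_0$ and $\mathbf p_1=P_r(\mathbf p_0)$ are hyperbolic for $R_r$. They lie on the same periodic orbit of the flow.

Since $e^{-Y/4}=o(\epsilon^2)$, the curves in that theorem are $o(\epsilon)$-close to the image under $\Psi$ of the graph of $\Lambda$. By Cauchy's inequality they are therefore graphs over $\varpi$, with slope $o(1)$, near $-\epsilon[0,4]$ and $-\epsilon[2,2\pi]$. Near $\mathbf p_0$ and $\mathbf p_1$ they are local invariant curves of a real map, so they are real for real $\varpi$.

By \eqref{eqn:K}, the flow from $\psi=0$ to $\psi=-\pi/2$ is $(\varpi,L)\mapsto(\varpi+\pi\epsilon,L)+O(\epsilon^2)$. On the section $\psi=-\pi/2$, both curves are graphs over intervals containing $\varpi=0$. Reversibility acts on this section as $\varpi\mapsto-\varpi$. It exchanges the images of $\mathbf p_0$ and $\mathbf p_1$, and hence the two curves. These are thus $L=f(\varpi)$ and $L=f(-\varpi)$ for some analytic $f$. The difference $f(\varpi)-f(-\varpi)$ is odd, and by Theorem~\ref{thm:tool} it is not identically zero. So the curves cross with finite odd multiplicity.

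Applying powers of $P_r$, we obtain a cycle of hyperbolic fixed points of $R_r$ in which each unstable curve crosses the next stable curve topologically. By the theorem of Burns and Weiss \cite{BW95}, a surface diffeomorphism has a compact invariant set of positive topological entropy near such a cycle. This proves (i).

Let $F$ be a real-meromorphic first integral. It restricts to an $R_r$-invariant real-meromorphic function on the section $\psi=0$. A meromorphic germ in one variable that is invariant under a contraction is constant. Hence $F$ has a constant value $c\in\Cset\cup\{\infty\}$ on the unstable curve of $\mathbf p_0$. Replacing $F$ by $1/F$ if necessary, we may assume that $c\ne\infty$.

Write $F=F_1/F_2$ near $\mathbf p_1$. The forward iterates of the crossing point tend to $\mathbf p_1$ along its stable curve. Through each of them passes an arc of the unstable curve, not contained in the stable curve, on which $F_1-cF_2$ vanishes. So $F_1-cF_2$ also vanishes on the stable curve. If it were not identically zero, its complex zero set would be a curve with singular points accumulating at $\mathbf p_1$, which is impossible. Thus $F=c$ on an open set, and hence on $\M_2(h)$.
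\end{proof}

\section{Spatial case}

We deduce part (iii) of Theorem~\ref{thm:main} from part (ii). The planar component $\M_2(h)$ is the invariant submanifold $x_3=p_3=0$ of $\M_3(h)$. Let $\Kset$ be the field of real-meromorphic functions on $\M_2(h)$.

A nonzero real-meromorphic function $F$ on $\M_3(h)$ has a leading part $F^\circ\in\Kset(x_3,p_3)$ along $\M_2(h)$. It is the quotient of the lowest-order terms in $(x_3,p_3)$ of a local numerator and denominator, and it is homogeneous of some degree $\ord F$. The normal variational equation defines a derivation of $\Kset(x_3,p_3)$ which extends the planar vector field. This derivation annihilates $F^\circ$ whenever $F$ is a first integral.

Suppose that $F_1,F_2$ are independent first integrals in involution. Give $x_3,p_3,\d x_3,\d p_3$ weight one, so that differential forms also have an order. As in Ziglin's lemma \cite{Z82}, we choose the pair so that the nonnegative integer
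\begin{equation}\label{eqn:defect}
\ord(\d F_1\wedge\d F_2)-\ord F_1-\ord F_2
\end{equation}
is minimal.

Near $\M_2(h)$, the section $\psi=0$ has coordinates $(\varpi,L,x_3,p_3)$ and symplectic form $\sqrt{ma}\,\d L\wedge\d\varpi+\d p_3\wedge\d x_3$. The part of degree $\ord F_1+\ord F_2-2$ in $\{F_1,F_2\}=0$ gives
\[
\frac{\partial(F_1^\circ,F_2^\circ)}{\partial(x_3,p_3)}=0.
\]
This holds on the section, hence on an open subset of $\M_2(h)$ by invariance, and hence everywhere. So $F_1^\circ$ and $F_2^\circ$ are algebraically dependent over $\Kset$.

Take a relation with the fewest monomials and with one coefficient equal to $1$. Applying the derivation gives a relation with fewer monomials, which must be trivial. Thus all coefficients are first integrals on $\M_2(h)$, and they are constant by part (ii).

There is therefore a nonzero polynomial $\mathscr P$ over $\Cset$ with $\mathscr P(F_1^\circ,F_2^\circ)=0$. We take it of minimal degree and weighted homogeneous, of weight $w$ say, with respect to $\ord F_1$ and $\ord F_2$. We may assume that $\partial_2\mathscr P\ne0$. Put $\tilde F_2=\mathscr P(F_1,F_2)$. Then $\ord\tilde F_2>w$, while minimality of the degree gives $\ord\partial_2\mathscr P(F_1,F_2)=w-\ord F_2$. Since
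\[
\d F_1\wedge\d\tilde F_2=\partial_2\mathscr P(F_1,F_2)\,\d F_1\wedge\d F_2,
\]
the integrals $F_1,\tilde F_2$ are independent and in involution, and they have a smaller value of \eqref{eqn:defect}. This contradiction completes the proof of Theorem~\ref{thm:main}.
\qed

\begin{rmk}
The proof gives no explicit value of $h_0$, and it does not cover all energies below the first Lagrange value. In the spatial case it excludes a complete set of integrals in involution, but not a single additional integral.
\end{rmk}

\appendix
\section{The semistandard map}

The map $\mathscr F$ in \eqref{eqn:ssm} is a holomorphic automorphism of $\Cset^2$. Let $\Pi^u,\Pi^s$ be the half-planes \eqref{eqn:Pi}, with $T$ large.

\begin{lem}\label{lem:ssm}
Let $v^u$ and $v^s$ be holomorphic on $\Pi^u$ and $\Pi^s$, with $|v^{u,s}-1|\le1/20$. Suppose that the curves $(2/t^2,-2v^{u,s}(t)/t)$ are mapped into themselves by $\mathscr F^{-1}$ and $\mathscr F$, respectively. Then $v^u\not\equiv v^s$ on $\Pi^u\cap\Pi^s$.
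\end{lem}

\begin{proof}
On the second curve $\mathscr F$ acts by $t\mapsto te^{v^s/t}=t+v^s+O(1/t)$. If $t_0>0$, its iterates thus satisfy $|\arg t_j|<\pi/4$. The numbers $y_j=\log(2/t_j^2)$ obey $y_{j+1}-2y_j+y_{j-1}=e^{y_j}$. Taking imaginary parts shows that $|\im y_j|$ is a convex sequence. It is bounded and vanishes at $j=0$, so it vanishes identically. Hence $v^s$ is real on the positive axis. In the same way $v^u$ is real on the negative axis. Both functions extend by reflection to the conjugate half-planes.

Suppose that $v^u=v^s$ on $\Pi^u\cap\Pi^s$. Then the four pieces define one bounded holomorphic function $v$ outside a square, and $v$ extends to infinity. Therefore $s\mapsto(2s^2,-2s\,v(1/s))$ is the germ of a smooth complex curve at the origin. By analytic continuation it is invariant, and $\mathscr F$ acts on it by $s\mapsto se^{-sv(1/s)}$. This map has derivative $1$ at $s=0$ and is not the identity.

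Let $\mathscr C$ be the connected component of this germ in the space of all germs of smooth complex curves in $\Cset^2$. It is a Riemann surface, Hausdorff by the identity theorem, and $\mathscr F$ induces an automorphism of it. The coordinate $\eta$ is a nonconstant holomorphic function on $\mathscr C$, so the universal cover of $\mathscr C$ is the plane or the disk. An automorphism of either that fixes a point with derivative $1$ is the identity. This is a contradiction.
\end{proof}

\end{document}
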